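\documentclass[oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Classification of fillings of $(2,n)$ torus links]{Classification of exact Lagrangian fillings of Legendrian $(2,n)$ torus links}
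\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ekholm, Honda, and K\'alm\'an built a Catalan number $C_n$ of exact Lagrangian fillings of the Legendrian $(2,n)$ torus link with maximal Thurston--Bennequin number, and Pan proved that no two of them are isotopic. We show that there are no others: every exact Lagrangian filling, orientable or not, is Hamiltonian isotopic to one of these. This proves Casals' ADE conjecture in type $A$. For the proof, we close up a filling to a hyperbolic surface and use holomorphic planes in its complement to split off a saddle.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda$ be a Legendrian link in $(\R^3,\ker\alpha)$, where $\alpha=dz-y\,dx$. An {\bf exact Lagrangian filling} of $\Lambda$ is a properly embedded surface $L\subset(\R_t\times\R^3,d(e^t\alpha))$ that equals a half-cylinder $[T,\infty)\times\Lambda$ outside a compact set, and on which $e^t\alpha$ has a compactly supported primitive. We assume nothing about the orientability, connectedness or Maslov class of $L$.

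For $n\ge1$, let $\Lambda_n$ be the Legendrian $(2,n)$ torus link with maximal Thurston--Bennequin number. By pinching its $n$ crossings in different orders, Ekholm, Honda, and K\'alm\'an \cite{EHK} obtained
$$C_n=\frac1{n+1}\binom{2n}{n}$$
fillings of $\Lambda_n$. Pan \cite[Theorem 1.1]{Pan} showed that no two of them are exact Lagrangian isotopic, so that $C_n$ is a lower bound for the number of fillings. We prove the matching upper bound.

\begin{thm}[see Theorem \ref{graph} and Section \ref{final}]\label{main}
For every $n\geq1$, each exact Lagrangian filling of $\Lambda_n$ is carried by a compactly supported Hamiltonian isotopy to exactly one of the $C_n$ fillings of \cite{EHK}. Thus $\Lambda_n$ has exactly $C_n$ exact Lagrangian fillings, both up to Hamiltonian isotopy and up to exact Lagrangian isotopy.
\end{thm}

The proof gives the same count for fillings in the standard $4$-ball.

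\begin{cor}\label{cor}
Every exact Lagrangian filling of $\Lambda_n$ is connected and orientable, has Maslov class zero, and is Hamiltonian isotopic to a decomposable filling.
\end{cor}

Theorem \ref{main} was conjectured by Casals and Gao \cite{CG}, and it is the type $A$ case of Casals' ADE conjecture \cite[Conjecture 5.1]{Cas}. The case $n=1$ is the theorem of Eliashberg and Polterovich \cite{EP}. Thomson \cite{Tho} classified the oriented fillings for $n=2$. To our knowledge, even finiteness was open for all $n\ge3$. Other constructions of $C_n$ fillings appear in \cite{STWZ,TZ}, and Hughes \cite{Hug} matched the fillings of \cite{TZ} with those of \cite{EHK}. We do not treat types $D$ and $E$.

\begin{rmk}
When $n$ is even, the definition in \cite{Pan} lets the primitive take different constant values on the two ends of $L$. This gives no new exact Lagrangian isotopy classes. Indeed, translating one end in the $z$ direction by a compactly supported function $g(t)$ changes its constant by $\int e^tg'\,dt$, and any value is attained by a small $g$ supported far out.
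\end{rmk}

We argue by induction on $n$. As in \cite{TZ,CZ}, we think of the known fillings as graphs of two-valued functions on the plane, indexed by triangulations of an $(n+2)$-gon. An ear of the triangulation corresponds to a chord that can be pinched first \cite{Hug}. In Pan's computation, such a chord bounds a single rigid holomorphic disk. We show that an arbitrary filling has an ear in a geometric sense, and that an ear can be split off.

To find the ear, we close up the filling to a Lagrangian surface $\Sigma$ with a hyperbolic metric. Each side of the polygon gives an explicit holomorphic plane in the complement of $\Sigma$. This plane moves in a one-parameter family until it breaks into two planes. Positivity of intersections restricts how the asymptotic geodesics of these planes can cross, and an Euler characteristic count forces two of them to coincide. To split off the ear, we remove two symplectic planes and two Lagrangian quadrants from $\R^4$. What remains is subcritical, so the unknown part of the filling can be compressed into a neighborhood of a graph and moved away from the ear.

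Several ingredients are borrowed. Punctured curves in the complement of a Lagrangian surface were used for classification problems in \cite{DGI,CDR,Tho}. The use of a hyperbolic metric goes back to Viterbo and Eliashberg (see \cite[Section 1.7]{EGH}). Confining curves by hypersurfaces foliated by holomorphic curves is a familiar device from the method of filling by disks, which underlies \cite{EP}. The deformation in Section \ref{remove} is a form of symplectic inflation.
\vspace{.1in}

{\bf Outline.}
In Section \ref{prelim}, we restate the problem in the cotangent bundle of the plane and collect some tools. In Section \ref{results}, we define ears, prove that they exist and can be removed, and deduce Theorem \ref{main}.

\section{Preliminaries}\label{prelim}

Section \ref{quoted} lists the results that we quote. Section \ref{plane} sets up the model in which we work, and Section \ref{tools} contains three general lemmas. Throughout, ``at infinity'' means ``outside a compact set''.

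\subsection{Results from the literature}\label{quoted}

\begin{thm}[{\cite{Gro}, \cite[Sections 9.4 and 9.5]{MS}}]\label{gromov}
If a connected exact symplectic $4$-manifold is identified with $\R^4$ at infinity, then it is symplectomorphic to $\R^4$ by a map that agrees with this identification at infinity. Every compactly supported symplectomorphism of $\R^4$ is generated by a compactly supported Hamiltonian. There is no closed exact Lagrangian in $\R^4$.
\end{thm}

\begin{thm}[{\cite{EP} for $S=\R^2$, \cite[Theorem 1.1]{CDR}}]\label{fiber}
Let $S$ be a connected open oriented surface of finite type. A Lagrangian in $T^*S$ that is diffeomorphic to $\R^2$ and equals a cotangent fiber at infinity is carried to that fiber by a compactly supported Hamiltonian isotopy.
\end{thm}

\begin{thm}[Seidel's isomorphism \cite{DR}]\label{seidel}
If $L$ is an exact Lagrangian filling of $\Lambda$, then $H_*(L;\Z_2)$ is isomorphic, as an ungraded vector space, to a linearized contact cohomology of $\Lambda$. In particular, its dimension is at most the number of Reeb chords of $\Lambda$.
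\end{thm}

Let $\Sigma$ be a closed Lagrangian surface with a hyperbolic metric in a symplectic $4$-manifold. The complement of $\Sigma$ has a negative cylindrical end over the unit cotangent bundle of $\Sigma$. The Reeb orbits are nondegenerate, and we identify them with oriented closed geodesics. Besides SFT compactness \cite{BEHWZ} and positivity of intersections, we use the following facts about finite energy holomorphic planes in this complement.
\begin{itemize}
\item A plane compactifies to a disk with boundary on $\Sigma$, and its Fredholm index is one less than the Maslov index of that disk \cite{CM}.
\item An immersed plane of index $1$ is regular \cite[Theorem 1]{Wen}.
\item Among planes asymptotic to a given simply covered orbit, being embedded is a homotopy invariant, by the adjunction formula \cite{Sie}.
\item A somewhere injective $C^\infty_{loc}$ limit of embedded curves is embedded \cite[Appendix E]{MS}.
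\end{itemize}

\subsection{Fillings in the cotangent bundle of the plane}\label{plane}

Write $\R^4=T^*\C$, with coordinates $q,p\in\C$ and Liouville form $\lambda=p\cdot dq$, where the dot is the Euclidean product.

\begin{defn}
An {\bf end of order $N\geq3$} is a two-valued function $\pm f$ on $\C\setminus0$ of the form $f=r^dF(\theta)$ in polar coordinates. Here $d\ge1$, $F(\theta+2\pi)=(-1)^NF(\theta)$, and $F$ has $N$ zeros in $[0,2\pi)$, all simple. The $N$ components of $\{f\neq0\}$ are the {\bf sectors}. Let $\Gamma_f$ be the graph of $\pm df$.

An {\bf $f$-filling} is a properly embedded Lagrangian $L\subset T^*\C$ that equals $\Gamma_f$ at infinity, such that $\lambda|_L$ has a primitive equal to $\pm f$ at infinity. Two $f$-fillings are {\bf equivalent} if they differ by a compactly supported symplectomorphism.
\end{defn}

A smooth family of $f$-fillings that is constant at infinity is generated by a compactly supported Hamiltonian, so its members are equivalent.

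Any two ends of order $N$ differ by a diffeomorphism of $\C\setminus0$ that sends rays to rays: match the zeros by a diffeomorphism of the circle, and then adjust the radius. We may send any sector to any sector, and prescribe the image of one ray in each sector. After we modify this map near $0$ to a diffeomorphism of $\C$, its cotangent lift identifies the fillings of the two ends. We call this a {\bf change of end}.

\begin{lem}\label{dict}
Let $f$ have order $n+2$. Equivalence classes of $f$-fillings correspond bijectively to fillings of $\Lambda_n$ up to compactly supported Hamiltonian isotopy.
\end{lem}

\begin{proof}
Take $f=\eps r^2\cos(N\theta/2)$, with $N=n+2$ and $\eps$ small. Then $\Gamma_f$ is the cone on a Legendrian link in $S^3$, namely the satellite of the standard unknot by the positive $2$-braid with $n+2$ crossings. This link is Legendrian isotopic to $\Lambda_n$ \cite[Proposition 6.4]{STWZ}. The condition on the primitive says that the radial Liouville form $\lambda-\frac12d(p\cdot q)$ has a compactly supported primitive on $L$. Hence a symplectomorphism that is homogeneous at infinity turns $f$-fillings into fillings of $\Lambda_n$ in $\R^4$.

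The symplectization of $\R^3$ is the complement in $\R^4$ of a closed ray. A generic filling misses this ray. Suppose that $L_0$ and $L_1$ miss it and are joined by a Hamiltonian isotopy supported in a ball. There is a Hamiltonian diffeomorphism, supported near a segment of the ray and away from $L_0\cup L_1$, that slides the ray along itself out of this ball. Conjugating by it gives an isotopy from $L_0$ to $L_1$ supported away from the ray.
\end{proof}

\begin{lem}\label{euler}
If $f$ has order $N$, then every $f$-filling $L$ satisfies $\chi(L)\ge4-N$.
\end{lem}

\begin{proof}
The standard diagram of $\Lambda_n$ has $N=n+2$ Reeb chords, and $L$ has no closed components. So Theorem \ref{seidel} gives $\chi(L)\ge2-N$.

Let $L_0$ be one of the fillings of \cite{EHK}, for which $\chi(L_0)=4-N$. Glue the parts of $L$ and $L_0$ in a large ball to a closed surface in the double $S^4$ of that ball. The normal bundle of a Lagrangian is isomorphic to its tangent bundle, so the normal Euler number of this surface is $\pm k$, where $k=\chi(L)-\chi(L_0)$. Whitney's congruence (see \cite{Mas}) gives $\pm k\equiv2(\chi(L)+\chi(L_0))\equiv 2k\pmod4$. Thus $4$ divides $k$. Since $k\ge-2$, we have $k\ge0$.
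\end{proof}

For orientable $L$ the lemma also follows from the formula $\chi(L)=-tb$ of \cite{Cha}. Theorem \ref{seidel} is not used anywhere else.

The Lagrangian planes transverse to the cotangent fiber form a contractible set, and at infinity the tangent planes of an $f$-filling $L$ lie in this set. So $L$ has a relative {\bf Maslov class} $m(L)\in H^1_c(L;\Z)$. It is preserved by equivalences and by changes of end.

\begin{defn}
An $f$-filling is {\bf graphical} if it is the graph of $\pm dg$, where $\pm g$ is a two-valued function on $\C$ such that
\begin{itemize}
\item $\pm g=\pm f$ at infinity;
\item near each point, $g$ is either a submersion or equal to $\re\zeta^{3/2}$ in a smooth chart $\zeta$;
\item the trivalent graph $\{g=0\}$ is a tree.
\end{itemize}
\end{defn}

These are the fillings of \cite{TZ}. They have $m(L)=0$, since they are transverse to the fibers away from finitely many points.

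\begin{lem}\label{count}
There are at most $C_{N-2}$ equivalence classes of graphical $f$-fillings.
\end{lem}

\begin{proof}
There are $C_{N-2}$ planar trivalent trees with $N$ given ends, up to compactly supported diffeomorphism. It is enough to show that two functions $g,g'$ with the same tree differ by a compactly supported diffeomorphism, because the cotangent lift of an isotopy to the identity then gives a family of $f$-fillings.

By the local normal forms, we may assume that $|g|=|g'|$ near the tree. On each complementary region, $|g|$ and $|g'|$ are then submersions to $(0,\infty)$ that agree outside a compact set. Each level set has two ends and no closed component, so it is a line. Thus both functions are trivial fibrations. Lift the unit vector field of $(0,\infty)$ to two vector fields that agree outside a compact set, and compare their flows, starting near the tree. We get a diffeomorphism carrying $|g|$ to $|g'|$ that acts on all high levels by one compactly supported diffeomorphism of the line. Interpolating this linearly to the identity makes the support compact.
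\end{proof}

\subsection{Three general lemmas}\label{tools}

Let $Y$ be a surface with cosphere bundle $M$, so that $T^*Y\setminus Y=\R_r\times M$. Let $k\subset M$ be an embedded $1$-manifold transverse to the contact structure. A surface $D$ is {\bf asymptotic} to $k$ if for $r\ll0$ it is the trace of a family of curves $k^r$ that converges smoothly to $k$ as $r\to-\infty$, with $r$-derivatives tending to zero. Holomorphic planes with simply covered orbits are examples. So is a smooth symplectic surface with boundary on $Y$, provided that the curve $k$ given by its inward normal directions is embedded. If $k$ is not compact, we require $k^r=k$ outside a fixed compact set.

\begin{lem}\label{slide}
Let $D$ be an embedded symplectic surface asymptotic to $k_0$, and let $k_s$, $s\in[0,1]$, be a compactly supported transverse isotopy. Then $D$ can be modified, arbitrarily close to a compact subset of $Y$, to an embedded symplectic surface that equals $\R\times k_1$ for $r\ll0$. The slices of the modified part are arbitrarily close to the curves $k_s$.
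\end{lem}

\begin{proof}
Let $\alpha_M$ be the contact form and let $y$ be a parameter on the curves. On the trace of a family $k^r$, the symplectic form has density $e^r\big(\alpha_M(\partial_yk^r)+d\alpha_M(\partial_rk^r,\partial_yk^r)\big)$. This is nonzero if the curves are transverse and vary slowly. So we may cut off the given family to the constant $k_0$ far down, and then follow $k_s$ slowly.
\end{proof}

The next lemma is an elementary case of Gromov's $h$-principle for subcritical isotropic embeddings.

\begin{lem}\label{arcs}
Let $a$ be a finite union of disjoint properly embedded arcs in an exact symplectic $4$-manifold.
\begin{enumerate}
\item The integral of the Liouville form over each arc can be changed by any amount by a compactly supported $C^0$-small perturbation.
\item If $a'$ is another such union, homotopic to $a$ with compact support, then a compactly supported Hamiltonian diffeomorphism carries $a$ into any given neighborhood of $a'$.
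\end{enumerate}
\end{lem}

\begin{proof}
In a Darboux chart where the arc is $(y,0,0,0)$, replace it by
$$\big(y,\,0,\,\eps\chi(y)\cos ky,\,c\,\eps\chi(y)\sin ky\big),$$
where $\chi$ is a bump function and $c\in[-1,1]$. The change in the integral is linear in $c$, with slope tending to infinity with $k$. This proves (1), also in families. For (2), a generic homotopy is an isotopy. By (1) we can perturb it so that the integrals stay constant. It is then generated by a compactly supported Hamiltonian.
\end{proof}

\begin{lem}\label{subcrit}
Let $S$ be a torus with two points removed. Let $V$ be a connected exact symplectic $4$-manifold that is identified with $T^*S$ at infinity, preserving Liouville forms. Then there is a symplectomorphism $V\to T^*S$ that agrees with this identification at infinity.
\end{lem}

\begin{proof}
Let $S'$ be $\R^2$ with three points removed. After exact changes of their Liouville forms, both $T^*S$ and $T^*S'$ are completions of a ball with three Weinstein $1$-handles attached. Hence they are exact symplectomorphic \cite[Chapter 11]{CE}, and we may replace $S$ by $S'$.

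Glue the three missing fibers into the end of $V$. By Theorem \ref{gromov} the result is $\R^4$, and the three fibers become disjoint Lagrangian planes that are standard at infinity. Apply Theorem \ref{fiber} in turn to $\R^2$ with zero, one and two punctures. We obtain a symplectomorphism to $\R^4$ that is the identity at infinity and preserves each of the three fibers.

Compactly supported diffeomorphisms of $\R^2$ form a connected group, so by cutting off a cotangent lift we can make the map fix these fibers pointwise. By the uniqueness of Weinstein neighborhoods up to Hamiltonian isotopy, we can make it the identity near them. Now remove the fibers again.
\end{proof}

\section{Main Results}\label{results}

In Section \ref{ears}, we define ears and state the two propositions behind the induction. The first is proved in Sections \ref{planes}--\ref{build}, and the second in Section \ref{remove}.

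\subsection{Ears}\label{ears}

Let $f_0=\frac23\re q^{3/2}$. The graph of $\pm df_0$ is the plane $\Pi=\{q=\bar p^2\}$. Put $x=q-\bar p^2$. Then $(x,p)$ are Darboux coordinates, and $\Pi=\{x=0\}$. For a unit vector $v\in\C$, set
$$H_v=\{x\in\R_{\ge0}v,\ p\in\R v\}.$$
This is a symplectic half-plane with boundary on $\Pi$. If $v^3=1$, then $H_v$ is the region $\{(q,c\,df_0(q)):|c|\le1\}$ between the two sheets of $\Pi$ over the ray $q\in\R_{\ge0}v$. The corresponding region over the negative real axis is the Lagrangian half-plane
$$\Delta=\{x\in\R_{\le0},\ p\in i\R\}.$$
We also use the band and the open sector
$$B=\{x=0,\ (\im p)^2\le1+4(\re p)^2\}\subset\Pi,\qquad\Omega=\{|\arg q-\pi|<\pi/3\}\subset\C.$$

{\bf Toric coordinates.} The Liouville flow of $\lambda'=\lambda-\frac23d(p\cdot q)$ consists of the scalings $(x,p)\mapsto(c^2x,cp)$. Let $x_j,p_j$ be the components of $x,p$ in the orthonormal basis $v_1=e^{3\pi i/4}$, $v_2=e^{-3\pi i/4}$. On the punctured $(p_j,x_j)$-plane, let $\theta_j$ be the scaling-invariant function that equals the polar angle on the unit circle. Then
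$$\lambda'=\mu_1\,d\theta_1+\mu_2\,d\theta_2$$
for positive functions $\mu_j$. The coordinates $(\theta,\mu)$ identify the complement of the two planes $H_{v_j}\cup H_{-v_j}$ with $T^2\times\R_{>0}^2\subset T^*T^2$. In these coordinates $\Pi$ consists of the four quadrants $\theta\in\{0,\pi\}^2$, and $\Delta$ is $\Delta_0\times\{\mu_1=\mu_2\}$, where $\Delta_0$ is the segment $\{\theta_1+\theta_2=\pi,\ 0\le\theta_1\le\pi\}$.

Let $E$ be the union of the two planes with the two quadrants $\theta=(0,0)$ and $\theta=(\pi,\pi)$. These quadrants lie in $B$, and
$$\R^4\setminus E=S\times\R^2_{>0},\qquad S=T^2\setminus\{(0,0),(\pi,\pi)\}.$$
The set $\Delta\setminus0$ lies in $T^*\Omega$, and it misses $H_v$ whenever
\begin{equation}\label{range}
|\arg v|\le\pi/4\qquad\text{or}\qquad2\pi/3\le|\arg v|\le3\pi/4 .
\end{equation}
Fix open disks $\Delta_0\subset U\Subset U'\Subset S$ and a thin closed cone $\cK$ around the positive diagonal of $\R^2$, so that $U'\times(\cK\setminus0)$ has these two properties as well.

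{\bf The model end.} For $N\ge4$, change the angular part of $f_0$ in a tiny interval around $\arg q=\pi$, so that it has $N-2$ zeros there instead of one. We keep its values tiny, and we do not increase the maximum of the absolute value of its derivative. This gives an end $f$ of order $N$ such that $\Gamma_f$ agrees with $\Pi\setminus 0$ outside the product of a compact subset of $U$ with $\cK$. We call $f$ the {\bf model end}. For this end, the exactness condition on a filling says that $\lambda'$ has a compactly supported primitive.

\begin{defn}
A filling $L$ of the model end has an {\bf ear} if there are an open set $W\subset\R^4$ with compact complement and a symplectic embedding $\varphi:W\to\R^4$ such that
\begin{itemize}
\item $\varphi$ is the identity at infinity;
\item $W$ contains $B\cup\bigcup_{v^3=1}H_v$, and $\varphi^{-1}(L)$ agrees with $\Pi$ near this set.
\end{itemize}
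\end{defn}

\begin{prop}\label{exist}
Every filling of an end of order $N\ge4$ has an ear after a suitable change of end.
\end{prop}

\begin{prop}\label{split}
Let $N\geq4$, and suppose that all fillings of ends of order $N-1$ are equivalent to graphical ones. Then so is every filling of the model end of order $N$ that has an ear.
\end{prop}

\subsection{Holomorphic planes}\label{planes}

In this section and the next, $N\ge4$, $f=\re q^{N/2}$, and $L$ is an $f$-filling.

{\bf Closing up the filling.} Away from the origin, use local coordinates $t+is=\pm q^{N/2}$ with dual coordinates $(\tau,\sigma)$. Then $\Gamma_f=\{\tau=\pm1,\ \sigma=0\}$. Choose $b>1$ so that $L$ agrees with $\Gamma_f$ over $\{|t+is|\ge b-1\}$, and let $Q=\{|s|\le b\}\subset\C$. In each sector $i\in\Z/N$, the domain $Q$ has an arm $\{t\ge b,\ |s|\le b\}$. It has $N$ boundary lines, which we call {\bf seams}. The $i$-th seam runs from arm $i$ to arm $i+1$.

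Let $\widehat Q$ be the double of $Q$. The reflection of $\widehat Q$ lifts to a symplectic involution of $T^*\widehat Q$, and $L\cap T^*Q$ together with its mirror image is a smooth Lagrangian. Over each doubled arm, it is the product of the two lines $\tau=\pm1$ with the zero section of $T^*S^1$. Replace these two lines by a convex U-shaped curve $c$ that agrees with them for $t\le b+1$ and has a single vertical tangency, at its tip $(t,\tau)=(b+2,0)$. Doing so in every arm gives a closed Lagrangian $\Sigma\subset T^*\widehat Q$. Put $\Sigma_+=\Sigma\cap T^*Q$.

Over the $i$-th seam, $\Sigma$ is a circle $\gamma_i$, which bounds a convex disk $F_i$ in the plane $\{\sigma=0\}$. In the $i$-th arm, let $\nu_i\subset\Sigma$ be the circle $\{\text{tip}\}\times S^1$, cooriented from $\tau<0$ to $\tau>0$. The {\bf weight} $w(\delta)$ of an oriented loop $\delta\subset\Sigma$ is its algebraic intersection number with $\bigcup\nu_i$. Orient $\gamma_i$ so that it crosses $\nu_i$ and $\nu_{i+1}$ positively. Since the primitive of $\lambda|_L$ equals $\pm t$ on the sheets $\tau=\pm1$, there is a constant $a>0$ such that
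\begin{equation}\label{area}
\int_\delta\lambda=-a\,w(\delta)
\end{equation}
for all loops $\delta$. At a negative puncture, the boundary orientation is opposite to the Reeb orientation. So a plane asymptotic to a geodesic $\delta$ has area $a\,w(\delta)$.

Cutting $\Sigma_+$ along the $\nu_i$ gives a compact surface with corners $L^\circ$, whose interior is diffeomorphic to $L$. Its boundary consists alternately of {\bf seam sides} and {\bf $\nu$-sides}. Each $\nu_i$ gives two $\nu$-sides of {\bf type} $i$. One is an {\bf entrance}, through which positively crossing curves enter $L^\circ$, and the other is an {\bf exit}. Each seam side joins an entrance to an exit.

{\bf The almost complex structure.} Choose a reflection-invariant Weinstein neighborhood of $\Sigma$ that respects the product structure over the arms and near the seams. We arrange that the cotangent fiber of $c$ at its tip lies in $\{\tau=0\}$. Let $y$ be a parameter on $c$.

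Every component of $L^\circ$ has at least $N$ $\nu$-sides. Hence the arcs $\nu_i\cap\Sigma_+$ are essential and pairwise non-parallel. Also $\chi(\Sigma_+)=\chi(L)-N<0$. So $\Sigma_+$ has a hyperbolic metric with geodesic boundary in which these arcs are geodesics orthogonal to the boundary. Pulling it back by a diffeomorphism and doubling, we get a reflection-invariant hyperbolic metric on $\Sigma$ in which $\gamma_i$ is a geodesic with unit normal $\partial_s$, and $\nu_i$ is a geodesic with unit normal $\partial_y$. Let $M$ be the unit cotangent bundle.

We call the following properly embedded symplectic surfaces {\bf barriers}:
\begin{itemize}
\item the planes $\{\sigma=\text{const}\ne0\}$ over the seams;
\item the cylinders $\{(t,0)\}\times T^*S^1$, for $t>b+2$, in the arms.
\end{itemize}
They are disjoint from $\Sigma$. We call the surfaces with $\sigma=0$ or $t=b+2$ {\bf limit barriers}.

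Near $\Sigma$, a barrier is the set of covectors along $\gamma_i$ or $\nu_i$ with a fixed normal component. This component is nonzero for $\gamma_i$ and negative for $\nu_i$. Consider the compatible almost complex structure on $T^*\Sigma\setminus\Sigma$ that exchanges the horizontal lift of a vector at a covector $\xi$ with $|\xi|$ times its vertical lift, up to sign. It is cylindrical. The barriers are holomorphic for it, because the unit normal of a geodesic is parallel.

Extend it to a compatible reflection-invariant $J$ on $T^*\widehat Q\setminus\Sigma$ that makes all barriers and limit barriers holomorphic. This is possible because, for both kinds, the condition is that $J$ preserve the splitting into the $(t,\tau)$- and $(s,\sigma)$-planes. At infinity, take $J$ to be the Sasaki structure of a metric on $\widehat Q$ that equals $dt^2+ds^2$ on the arms and near the seams. By monotonicity, planes of bounded area then stay in a bounded set. Finally, choose $J$ generic in a bounded part of the interior of $T^*Q$, away from the barriers and the cylindrical end, so that all somewhere injective planes in the interior of $T^*Q$ that miss the barriers and limit barriers have nonnegative index.

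\begin{lem}\label{break}
For each $i$, there are embedded holomorphic planes $D_i^-$ and $D_i^+$ in the interior of $T^*Q$, asymptotic to closed geodesics $\delta_i^-$ and $\delta_i^+$ in the interior of $\Sigma_+$, and a holomorphic pair of pants $P_i$ in $\R\times M$, with the following properties.
\begin{enumerate}
\item Each $\delta_i^\pm$ meets $\bigcup\nu_j$ exactly once, positively. The crossing is on $\nu_i$ for $\delta_i^-$ and on $\nu_{i+1}$ for $\delta_i^+$.
\item The planes miss all barriers and limit barriers, and have Maslov index $1$. Two of them are disjoint if their geodesics are different.
\item $P_i$ has positive ends at $\delta_i^\pm$ and a negative end at $\gamma_i$. Its projection to $M$ lies over the interior of $\Sigma_+$, and over each $\nu_j$ it contains only directions that cross $\nu_j$ positively.
\item The projection of $P_i$ to $M$ misses the orbits $\delta_j^\pm$ for all $j$.
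\end{enumerate}
\end{lem}

\begin{proof}
The interior of $F_i$ is an embedded holomorphic plane asymptotic to $\gamma_i$. It has Maslov index $2$, and hence index $1$. Let $\cM_i$ be its component in the moduli space of planes asymptotic to $\gamma_i$. All planes in $\cM_i$ are embedded and regular, so $\cM_i$ is a $1$-manifold.

The disk $F_i$ misses the barriers. By homotopy invariance and positivity of intersections, so does every $u\in\cM_i$. An isolated intersection with a limit barrier would persist to nearby barriers. Hence every $u\ne F_i$ lies in the interior of $T^*Q$ or in its mirror image. The reflection exchanges these two kinds of planes, so $F_i$ disconnects $\cM_i$. Therefore $\cM_i$ is a line, and it contains a sequence $u_k$ of planes in $T^*Q$ that leaves every compact subset of $\cM_i$. These planes have area $2a$, so a subsequence converges to a holomorphic building that is not a single smooth plane.

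Let $\delta$ be an orbit of this building. Near $\Sigma$, the $\R$-action permutes the barriers. So the cylinder over $\delta$ has no isolated intersection with a barrier, since $u_k$ would then have one. In other words, $\delta$ crosses no $\gamma_j$, and it crosses the $\nu_j$ only positively. In particular $w(\delta)\ge0$.

The orbit $\delta$ corresponds to a circle in the domain of $u_k$, which bounds a disk. As $\delta$ is not contractible in $\Sigma$, the limit of this disk contains a nonconstant component in the top level, and so has positive area. By \eqref{area}, this area is $a\,w(\delta)$ if the disk lies on the upper side of $\delta$, and $-a\,w(\delta)$ otherwise. So the disk lies on the upper side, and $w(\delta)\ge1$. A node would similarly cut off a part of zero area, so there are no nodes. Thus each component has exactly one negative puncture, the top components are planes, and their weights are positive with sum $2$.

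Homotopic closed geodesics coincide, so all cylinders in the lower levels are trivial. Hence there are exactly two planes $D_i^\pm$ in the top level, each of weight one, and a pair of pants $P_i$ below them. Since $\delta_i^-+\delta_i^+$ is homologous to $\gamma_i$, we get (1). In view of their asymptotics, none of the three components lies in a barrier or limit barrier. Therefore they miss all of them, which gives (3) and the first claim in (2).

Orbits of weight one are simply covered, so the planes $D_i^\pm$ are somewhere injective, and therefore embedded. Their Maslov indices are at least $1$ by the choice of $J$, and they add up to $2$. So both equal $1$.

Each $D_j^\pm$ is disjoint from $F_i$ and is asymptotic to a different orbit. By homotopy invariance, it is disjoint from every plane in $\cM_i$, and in particular from $u_k$. If $D_j^\pm$ met a plane $D_i^\pm$ with a different geodesic, the intersection would be isolated and would persist to $u_k$. This proves (2). Finally, under the translations for which $u_k$ converges to $P_i$, the plane $D_j^\pm$ converges to $\R\times\delta_j^\pm$. An intersection of these two limits would persist in the same way. This proves (4).
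\end{proof}

\subsection{The position of the geodesics}\label{position}

From now on we use only the topological properties (1), (3) and (4) of Lemma \ref{break}.

In the universal cover $\mathbb H^2$ of $\Sigma$, the lifts of the components of $L^\circ$ are convex right-angled polygons, which we call {\bf tiles}. Each $\nu$-side $e$ of a tile $\cT$ lies on a line that cuts off a closed interval $I(e)$ of the circle at infinity $\R/\Z$, on the side away from $\cT$. For a fixed tile, these intervals are pairwise disjoint.

A lift of a geodesic $\delta_j^\pm$ that meets $\cT$ runs from an entrance of $\cT$ to an exit of the same type. These two sides determine the lift, since it is the axis of the unique deck transformation taking the first side to the second.

Project $P_i$ to $M$, and compactify its domain by three circles. Near these circles, it is transverse to the hypersurface lying over $\nu_i\cup\nu_{i+1}$. Make it transverse everywhere by a small compactly supported perturbation, which preserves (3) and (4). The preimage of $\nu_i$ has two boundary points, so it contains an arc from $\delta_i^-$ to $\gamma_i$. Likewise, the preimage of $\nu_{i+1}$ contains an arc from $\delta_i^+$ to $\gamma_i$. Cutting along these two arcs gives an {\bf octagon}.

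Let $\cO$ be a lift of this octagon to the unit cotangent bundle of $\mathbb H^2$. Its boundary lies over a single tile $\cT$. Four of its edges lie over $\nu$-sides: an entrance $e_1$ and an exit $e_4$ of type $i$, and an exit $e_2$ and an entrance $e_3$ of type $i+1$. The other four edges are orbit segments:
$$e_1\xrightarrow{\ \gamma_i\ }e_2,\qquad e_3\xrightarrow{\ \delta_i^+\ }e_2,\qquad e_3\xrightarrow{\ \gamma_i\ }e_4,\qquad e_1\xrightarrow{\ \delta_i^-\ }e_4 .$$
The two segments of $\gamma_i$ are seam sides of $\cT$. The {\bf chord} $\kappa$ of $\cO$ is the geodesic segment joining their midpoints. Every seam side of a tile is an end of exactly one chord.

Each point of $\cO$ determines an oriented geodesic, with backward and forward endpoints $z_-$ and $z_+$. Since $\cO$ is a disk, we can lift these to a map
$$(z_-,z_+):\cO\longrightarrow\{z_-<z_+<z_-+1\}\subset\R^2,$$
which is constant on the four orbit segments. By (3), there are lifts $I_k\subset\R$ of the intervals $I(e_k)$ such that $z_-\in I_k$ on the edge over $e_k$ for $k=1,3$, and $z_+\in I_k$ on the edge over $e_k$ for $k=2,4$. The four orbit segments show that
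$$I_1,I_3\ <\ I_2,I_4\ <\ I_1+1,I_3+1 .$$
The sides $e_1$ and $e_2$ are consecutive $\nu$-sides. Hence, for a suitable orientation of the circle,
\begin{equation}\label{order}
I_3<I_1<I_2<I_4<I_3+1 .
\end{equation}
So $e_1,e_3$ lie on one side of $\kappa$, which we call {\bf upstream}, and $e_2,e_4$ lie on the other, {\bf downstream}. The intervals of all other upstream $\nu$-sides lie in the gap $G_-$ between $I_3$ and $I_1$. Those of all other downstream $\nu$-sides lie in the gap $G_+$ between $I_2$ and $I_4$.

\begin{lem}\label{wind}
If a lift of some $\delta_j^\pm$ enters $\cT$ upstream of $\kappa$ and leaves $\cT$ downstream of $\kappa$, then it runs from $e_1$ to $e_4$ or from $e_3$ to $e_2$.
\end{lem}

\begin{proof}
Let $d=(d_-,d_+)$ be the endpoints of the lift. Its entrance and exit have the same type. So if the conclusion fails, then $d_-\in G_-$ or $d_+\in G_+$. In each case we show that a lift of $P_i$ takes the value $d$ at an interior point, contrary to (4).

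Suppose first that $d\in G_-\times G_+$. Going around $\partial\cO$, we pass the edges over $e_1,e_4,e_3,e_2$ in this order. On them we have, respectively,
\begin{equation}\label{four}
z_->d_-,\qquad z_+>d_+,\qquad z_-<d_-,\qquad z_+<d_+ .
\end{equation}
Hence $\partial\cO$ has winding number $\pm1$ around $d$, and $\cO$ takes the value $d$.

The remaining four cases are permuted by interchanging the roles of $\nu_i$ and $\nu_{i+1}$ and by reversing all geodesics. So assume that $d_-\in G_-$ and that the lift leaves through $e_2$. Let $\cO'$ be the lift of the octagon that is adjacent to $\cO$ along the edge over $e_2$. It belongs to the next tile $\cT'$ and has sides $e_k'$, with $e_3'=e_2$.

Lift the intervals of all $\nu$-sides of $\cT'$ other than $e'_3$ into $I_2$. The line through the seam side from $e_1$ to $e_2$ continues along the seam side from $e_3'$ to $e_4'$. So $I_4'$ is the lowest of these intervals, and the cyclic order \eqref{order} for $\cO'$ gives $I_4'<I_2'<I_1'$. Our geodesic is not a lift of $\delta_i^+$, because the lift of $\delta_i^+$ through $e_2$ comes from $e_3$. Hence it does not leave $\cT'$ through $e_2'$. It does not leave through $e_4'$, which has the wrong type. Therefore $d_+>I_4'$ and $d_+\notin I_2'$.

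Extend $(z_-,z_+)$ over the disk $\cO\cup\cO'$. Its boundary passes the edges over $e_1,e_4,e_3,e_2',e_1',e_4'$ in this order. On the first three, the first three inequalities of \eqref{four} hold. Over $e_1'$ we have $z_-\in I_1'-1\subset I_2-1$, so $z_-<d_-$. Over $e_4'$ we have $z_+\in I_4'$, so $z_+<d_+$. The edge over $e_2'$ lies in the convex set $\{z_+\in I_2'\}$, which misses $d$, and both of its endpoints satisfy $z_-<d_-$. Replacing it by a straight segment, we see that the winding number around $d$ is again $\pm1$.
\end{proof}

\begin{lem}\label{coincide}
For some $i$ we have $\delta_i^+=\delta_{i+1}^-$, and the following holds. In $L^\circ$, the geodesics $\delta_i^-$, $\delta_i^+$, $\delta_{i+1}^+$ are embedded arcs that cross pairwise exactly once. They run from one end to the other of an embedded rectangle, each end of which is an interval of $\partial L^\circ$ made of $\nu$-sides of types $i,i+1,i+2$ and the two seam sides between them.
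\end{lem}

\begin{proof}
Suppose that no two chords cross. Then the chords project to $N$ disjoint embedded arcs in $L^\circ$. Cut along them. One side of the $i$-th arc connects the entrances of types $i$ and $i+1$, and the other side connects the exits of these types. So the cut surface has exactly two boundary circles, one through all entrances and one through all exits. It has no closed components, and hence $\chi(L)+N\le2$. This contradicts Lemma \ref{euler}.

So some chord $\kappa$ is crossed by another chord $\kappa'$. One seam side of $\kappa'$ is upstream of $\kappa$, and the other is downstream. One of the two geodesics $\delta_j^\pm$ in the octagon of $\kappa'$ runs from the entrance next to the first of these sides to the exit next to the second. By Lemma \ref{wind}, this geodesic also belongs to the octagon of $\kappa$. Thus \emph{two crossing chords share a geodesic, together with its two $\nu$-sides}. They have no seam side in common, so they belong to neighboring seams, say $i$ and $i+1$. Then $\delta_i^+=\delta_{i+1}^-$.

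Label the sides of $\kappa$ as before, and let $\delta_{i+1}^+$ run from $e_5$ to $e_6$ in the octagon of $\kappa'$. Then $e_1,e_2,e_5$ are consecutive $\nu$-sides, and so are $e_4,e_3,e_6$. By \eqref{order}, the cyclic order is $e_1,e_2,e_5,e_4,e_3,e_6$. The three geodesics join opposite sides in this list, so they cross pairwise once, inside the convex hull $R$ of the six sides.

It remains to see that $R$ embeds in $L^\circ$. Let $g\ne1$ be a deck transformation preserving $\cT$. The six sides project to different sides of $L^\circ$, so they are disjoint from their images under $g$. Hence $g\kappa$ and $g\kappa'$ cross neither $\kappa$ nor $\kappa'$. Since $g(\kappa\cup\kappa')$ is connected, its six sides all lie between $e_5$ and $e_4$, or all between $e_6$ and $e_1$. Thus $gR\cap R=\emptyset$.
\end{proof}

\subsection{Construction of an ear}\label{build}

\begin{proof}[Proof of Proposition \ref{exist}]
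Take $i$ as in Lemma \ref{coincide}, and consider the three disjoint planes $D_i^-,D_i^+,D_{i+1}^+$. We first turn them into half-planes with boundary on $L$, and then identify a neighborhood of these with the model.

{\bf Reopening the arms.} By an isotopy of $\Sigma_+$ preserving the $\nu_j$, move the three geodesics so that over $\{t\ge b\}$ they consist only of the curves $c\times\{s=0\}$ in the arms $i,i+1,i+2$. Also deform the metric to a product there, keeping $\partial_y$ normal to $\nu_j$. The covectors dual to the tangent vectors of the curves give a transverse isotopy in $M$. It avoids the directions that belong to barriers and limit barriers.

Lemma \ref{slide} now gives three smooth symplectic disks with boundary on the new curves. Their interiors are disjoint from each other, from $\Sigma$, and from all barriers and limit barriers. Over $\{t\geq b\}$ and near $\Sigma$, each disk is the product of the inside of $c$ with $\{s=\sigma=0\}$. Consequently, over some neighborhood of the ray $\{t\ge b+2,\ \tau=0\}$ in the $(t,\tau)$-plane of each arm, the disks consist of this product piece at most. Since the disks are compact, we may take the neighborhood to contain all points with $t$ large.

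Inside this neighborhood, open up the tip of $c$ to obtain two disjoint graphs over the $t$-axis. Choose them to equal $\tau=\pm1$ for large $t$, and to enclose zero signed area with these lines. Extend each disk by the region between the two graphs. A compactly supported area-preserving map of $\{t>b\}$ takes the graphs to the lines $\tau=\pm1$. Its product with the identity restores $L\cap T^*Q$.

We obtain three properly embedded symplectic half-planes in $T^*\C$ with boundary on $L$, whose interiors miss $L$ and each other. At infinity, they are the regions between the two sheets of $L$ over the central rays of the sectors $i,i+1,i+2$. Their inward normal covectors are still dual to the tangent vectors of their boundaries, for some metric on $L$.

The class $m(L)$ vanishes on each boundary arc. Indeed, compute Maslov indices in $T^*\widehat Q$ relative to the cotangent fibers. The disk $F_i$ shows that each passage through a tip contributes $1$, and each of our disks had Maslov index $1$ and passed through one tip.

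{\bf Comparison with the model.} Change to the model end, sending the three rays to the rays through $e^{-2\pi i/3}$, $1$ and $e^{2\pi i/3}$. Our half-planes, which we now call $D_v$ for $v^3=1$, agree with $H_v$ at infinity.

By Lemma \ref{coincide}, the arcs $\partial D_v$ lie in a band in $L$ with the same two ends as $B$, and they cross pairwise once. The lines $\partial H_v\subset B$ also cross pairwise once, so the two bands join their ends with the same twist. Thus there is an embedding $h:B\to L$, equal to the identity at infinity, whose image contains the three arcs in its interior. By the Weinstein neighborhood theorem, $h$ extends to a symplectic embedding $\varphi$ that is defined near $B$ and at infinity, and is the identity at infinity.

Three arcs in a disk that cross pairwise once can be isotoped, through pairwise transverse arcs, to three concurrent lines. Deform $h^{-1}(\partial D_v)$ to $\partial H_v$ in this way, and deform the metric linearly to the Euclidean one. The dual covectors form a compactly supported transverse isotopy. So by Lemma \ref{slide}, we may assume that $\varphi^{-1}(D_v)$ agrees with $H_v$ near $B$ and at infinity.

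It remains to extend $\varphi$ over a neighborhood of a compact disk in each $H_v$, so that this disk maps to the remaining compact disk in $D_v$. The boundary circle of this disk is homotopic, in the domain of $\varphi$, to the line $\partial H_v$ closed up at infinity. The form $\varphi^*\lambda-\lambda$ has integral zero on this loop, because the primitives of $\lambda$ on $L$ and on $\Pi$ agree at both ends of $B$. So the two disks have the same area, and $\varphi$ extends to an area-preserving diffeomorphism between them. The loop $d\varphi$ in $Sp(4,\R)$ is contractible, because both $m(L)$ and $m(\Pi)$ vanish on the arcs in question. So the identification of the symplectic normal bundles extends as well. The symplectic neighborhood theorem gives the extension of $\varphi$. After shrinking its domain, it is an embedding, and $\varphi^{-1}(L)$ agrees with $\Pi$ near $B\cup\bigcup H_v$.
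\end{proof}

\subsection{Removing an ear}\label{remove}

In this section $f$ is the model end of order $N$, and we assume that all fillings of ends of order $N-1$ are equivalent to graphical ones. Call an $f$-filling {\bf reduced} if it agrees with $\Pi$ outside a closed subset of $\R^4$ that is contained in $T^*\Omega$.

\begin{lem}\label{reduced}
A reduced filling $L$ is equivalent to a graphical one. In particular $m(L)=0$.
\end{lem}

\begin{proof}
A branch $\zeta$ of $\frac23q^{3/2}$ identifies $\Omega$ with the upper half-plane. There $\Pi$ is the graph of $\pm d\re\zeta$, and $L$ agrees with $\Pi$ over $\{\im\zeta\le2\eps\}$ for some $\eps>0$. Extend $f|_\Omega$ by $\pm\re\zeta$ to the whole $\zeta$-plane, and extend $L\cap T^*\Omega$ accordingly. We get a filling of an end of order $N-1$. By assumption, a compactly supported symplectomorphism takes it to a graphical filling.

Choose a diffeomorphism from the $\zeta$-plane to the upper half-plane that preserves $\re\zeta$ and is the identity on $\{\im\zeta\ge\eps\}$. Conjugating by its cotangent lift gives a compactly supported symplectomorphism of $T^*\Omega$. This takes $L$ to a graphical filling, whose tree has one additional vertex at $q=0$.
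\end{proof}

\begin{proof}[Proof of Proposition \ref{split}]
Let $L$ have an ear $\varphi:W\to\R^4$. We show that $L$ is equivalent to a reduced filling.

{\bf Step 1: we may assume that $E\subset W$ and that $\varphi^{-1}(L)$ agrees with $\Pi$ near $E$.} Let $W_0\subset W$ be the open set of points near which $\varphi^{-1}(L)$ agrees with $\Pi$. On $\{x\ne0\}$, write $x=re^{i\phi}$ and $p\cdot dx=p_r\,dr+p_\phi\,d\phi$. The interior of $H_v$ is $\{\phi=\arg v,\ p_\phi=0\}$, with coordinates $(r,p_r)$.

For $v$ as in \eqref{range}, the boundary of $H_v$ lies in $B$, and $H_v$ misses the region where $\Gamma_f$ differs from $\Pi$. So there is a compact set $Z\subset\{r>0\}$ such that the points of all these $H_v$ with $(r,p_r)\notin Z$ lie in $W_0$.

Consider a Hamiltonian $\chi(r,p_r)k(\phi)p_\phi$, cut off for large $|p_\phi|$, where $\chi\geq0$ has compact support in $\{r>0\}$ and equals $1$ on $Z$. On $\{p_\phi=0\}$, its flow changes only $\phi$. Choose $k$ so that the flow contracts the three intervals in \eqref{range} towards $0$ and $\pm2\pi/3$. After a long time, the flow $\Psi$ carries the four half-planes $H_{\pm v_j}$ into $W_0$. It is the identity near $\Pi$, so $\Psi(E)\subset W_0$. Replace $\varphi$ by $\varphi\circ\Psi$.

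{\bf Step 2: the complement of $E$.} Shrink $W$ so that $K=\R^4\setminus W$ is the product of a compact core of $S$ with a disk in $\R^2_{>0}$, and $\varphi$ is defined slightly beyond $\partial K$. Put $K^*=\R^4\setminus\varphi(W)$. Gluing by $\varphi$, form the symplectic manifold
$$V=(T^*S\setminus K)\cup K^* .$$
By Alexander duality $H^1(W)=0$, so $\varphi^*\lambda'-\lambda'$ is exact. Hence $\mu\cdot d\theta$ extends from $T^*S\setminus K$ to a Liouville form $\lambda_V$ on $V$. Lemma \ref{subcrit} gives a symplectomorphism $\Phi:V\to T^*S$ that is the identity at infinity.

Let $\beta=d\theta_1+d\theta_2$. The form $\Phi^*\beta-\beta$ on $T^*S\setminus K$ is closed and vanishes at infinity, so it is exact by the choice of $K$. Thus $\beta$ extends from $T^*S\setminus K$ to a closed form $\beta_V$ on $V$. Since $H^1_c(T^*S)=0$, the forms $\lambda_V$ and $\beta_V$ differ from $\Phi^*(\mu\cdot d\theta)$ and $\Phi^*\beta$ by differentials of compactly supported functions.

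Extend $L\setminus\varphi(E)$ over the region $\mu\notin\R_{>0}^2$ by the two fibers $\theta=(\pi,0)$ and $\theta=(0,\pi)$. This gives a Lagrangian $L'\subset V$ on which $\lambda_V$ has a compactly supported primitive. At infinity, $L'$ equals a Lagrangian cone $C\subset T^*S$. The cone $C$ lies over a compact subset of $U$, and it consists of the two fibers wherever $\mu\notin\cK$.

On $U$ we have the real function $\vartheta=\theta_1+\theta_2-\pi$, which vanishes on $\Delta_0$ and hence on both fibers. Extend it to a function $\tilde\vartheta$ on $S$. Then $\beta-d\tilde\vartheta$ defines a class in $H^1(S,U;\R)$. Pulling it back by $\Phi$ and the projection to $S$, we get a class
$$\ell\in H^1_c(L';\R).$$

{\bf Step 3: shrinking the unknown part.} Let $\one=(1,1)$. Choose a smooth function $\rho:(0,1]\to[0,1]$ with $\rho(1)=0$ and $\rho=1$ on $(0,\frac12]$, and set
$$\psi_\eps(\theta,\mu)=\big(\theta,\ \eps\mu+\rho(\eps)\one\big),\qquad0<\eps\le1 .$$
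This map sends $S\times\R^2_{>0}$ into itself, and pulls $\mu\cdot d\theta$ back to $\eps\,\mu\cdot d\theta+\rho(\eps)\beta$. Let $X_\eps$ be obtained from $\R^4\setminus\psi_\eps(K)$ by gluing in $K^*$ along $\varphi\circ\psi_\eps^{-1}$. It has a Liouville form equal to $\lambda'$ on the first piece and to $\eps\lambda_V+\rho(\eps)\beta_V$ on the second. The $X_\eps$ form a smooth family of symplectic manifolds that are standard at infinity, and $X_1=\R^4$.

Away from the zero section, $\psi_\eps$ translates the cone $C$ by $\rho(\eps)\one$. We cut off this translation far out, as follows. Let $\chi=\chi(\mu_1+\mu_2)$ equal $1$ up to a very large value of $\mu_1+\mu_2$ and then decrease very slowly to $0$. On $T^*U$, the function $\chi\vartheta$ generates the Hamiltonian vector field
$$\chi\,(\partial_{\mu_1}+\partial_{\mu_2})-\chi'\,\vartheta\,(\partial_{\theta_1}+\partial_{\theta_2}),$$
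which is tangent to the two fibers. Let $C_\eps$ be the image of $C$ under its flow for time $\rho(\eps)$. Then $C_\eps$ still lies over $U$, and consists of the two fibers wherever $\mu\notin\cK$. It equals $\psi_\eps(C)$ where $\chi=1$, and it equals $C$ where $\chi=0$. On $C_\eps$, the form $\mu\cdot d\theta$ has a primitive that equals $\rho(\eps)\vartheta$ in the first region and $0$ in the second.

Define $L_\eps\subset X_\eps$ to be $\psi_\eps(L')$ in the region where $\mu\in\R^2_{>0}$ and $\chi=1$, including $K^*$, to be $C_\eps$ further out, and to be $\Pi$ along $E$. This is a smooth family of Lagrangians equal to $\Gamma_f$ at infinity, with $L_1=L$. The part of $L_\eps$ outside $E$ is diffeomorphic to $L'$, so we may regard $\ell$ as a class in $H^1_c(L_\eps;\R)$. By construction,
\begin{equation}\label{flux}
\text{the Liouville form of $X_\eps$ restricts to $L_\eps$ in the class }\rho(\eps)\,\ell .
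\end{equation}

We now describe $L_\eps$ for small $\eps$. Choose three disjoint arcs $a_1,a_2,a_3\subset S\setminus U$, with ends on $\partial U$, such that $S$ retracts onto the spine $\cS=\overline U\cup a_1\cup a_2\cup a_3$. We regard $\cS$ as the subset $\cS\times\{\one\}$ of $\R^4$. Put
$$\cC=\overline U\times\{\mu\in\cK:\mu_1+\mu_2\ge1\}\subset T^*\Omega .$$

\emph{Claim. For every neighborhood $\cN$ of $\cS$ in $\R^4$ and all small $\eps$, there is a symplectomorphism $X_\eps\cong\R^4$, equal to the identity at infinity, under which $L_\eps$ agrees with $\Pi$ outside the union of $\cC$ and a compact subset of $\cN$.}

Indeed, $\Phi(L')$ lies over a compact subset of $S$. A compactly supported isotopy of $S$ fixing $\overline U$ moves this subset as close to $\cS$ as we like. Compose $\Phi$ with the cotangent lift of this isotopy, cut off for large $|\mu|$. Now $\Phi$ is the identity, and $\Phi(L')$ equals $C$, outside some compact set. For small $\eps$, the map $\psi_\eps$ sends this compact set close to $S\times\{\one\}$. So $\psi_\eps\circ\Phi\circ\psi_\eps^{-1}$ extends by the identity to the required symplectomorphism.

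{\bf Step 4: moving the arcs into $T^*\Omega$.} We claim that there is a Hamiltonian diffeomorphism $G$, compactly supported in $\R^4\setminus(\Pi\cup\cC)$, with $G(\cS)\subset T^*\Omega$. By Lemma \ref{arcs}, it is enough to homotope each open arc $a_k$ into $T^*\Omega$, with compact support in the complement of $\Pi\cup\cC$.

Keep two short end segments in $(U'\setminus\overline U)\times\{\one\}$ fixed, and slide the rest of $a_k$ along the diagonal to $\mu=\frac14\one$. The two connecting tracks lie in $T^*\Omega$. The middle part now lies in the ball $\{\mu_1+\mu_2<1\}\subset\R^4$, which misses $\cC$. The complement of $\Pi$ in this ball has fundamental group $\Z$, generated by a meridian of $\Pi$. The set
$$\big(U'\setminus\{(\pi,0),(0,\pi)\}\big)\times\{\tfrac14\one\}\subset T^*\Omega$$
is connected, contains the two endpoints of the middle part, and contains such a meridian. So the middle part can be homotoped into this set. This proves the claim.

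{\bf Step 5: the class $\ell$ vanishes on $L_\eps$.} By Step 4, Lemma \ref{arcs}(1) and the neighborhood theorem for isotropic arcs, there is a symplectic embedding $j$ of a neighborhood of $\cS$ into $T^*\Omega$ with the following properties. It is the identity near $\overline U\times\{\one\}$, it sends the open arcs $a_k$ into the complement of $\Pi\cup\cC$, and
$$\int_{a_k}(j^*\lambda'-\lambda')=-\int_{a_k}(\beta-d\tilde\vartheta),\qquad k=1,2,3 .$$
Let $j_k$ be obtained from $j$ by one full twist of the symplectic normal bundle along a short piece of $a_k$. It has the same properties.

Apply the Claim of Step 3 to a neighborhood $\cN$ that is small enough for these four embeddings. Replace $L_\eps\cap\cN$ by its image under $j$. The result is an embedded Lagrangian. By \eqref{flux} and the choice of the integrals, it is an $f$-filling, and it is reduced. The same holds for each $j_k$. By Lemma \ref{reduced}, all four fillings have vanishing Maslov class.

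Let $\ell_k\in H^1_c(L_\eps;\R)$ be the pullback of the class in $H^1(S,U;\R)$ dual to $a_k$. A full twist changes the Maslov index of a path by $\pm2$ each time the path runs along $a_k$. So the Maslov classes obtained from $j_k$ and $j$ differ by $\pm2\ell_k$, and therefore $\ell_k=0$. Since $\ell$ is a linear combination of the $\ell_k$, it vanishes.

{\bf Step 6: conclusion.} By Moser's argument, there is a smooth family of symplectomorphisms $X_\eps\cong\R^4$ that are the identity at infinity, starting from the identity of $X_1$. By \eqref{flux} and Step 5, they turn the $L_\eps$ into a family of $f$-fillings. All of these are equivalent to $L_1=L$. For small $\eps$, the identification in Step 3 differs from this one by a compactly supported symplectomorphism. Choose $\cN$ in Step 3 so that $G(\cN)\subset T^*\Omega$. Then $G(L_\eps)$ is a reduced filling equivalent to $L$, and Lemma \ref{reduced} completes the proof.
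\end{proof}

\subsection{Proof of the main theorem}\label{final}

\begin{thm}\label{graph}
For every $N\ge3$, each filling of an end of order $N$ is equivalent to a graphical one.
\end{thm}

\begin{proof}
The statement is invariant under a change of end. For $N=3$, take the end $f_0$. A filling has one end, no closed components, and Euler characteristic at least $1$ by Lemma \ref{euler}. So it is diffeomorphic to $\R^2$. It equals the plane $\Pi=\{x=0\}$ at infinity, so by Theorem \ref{fiber} it is equivalent to $\Pi$, which is graphical. For $N\ge4$, the theorem follows by induction from Propositions \ref{exist} and \ref{split}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
By Theorem \ref{graph} and Lemmas \ref{dict} and \ref{count}, the link $\Lambda_n$ has at most $C_n$ fillings up to compactly supported Hamiltonian isotopy. By \cite[Theorem 1.1]{Pan}, the $C_n$ fillings of \cite{EHK} are pairwise not exact Lagrangian isotopic, and so they lie in different classes. Hence each class contains exactly one of them. These fillings are decomposable, connected and orientable, and have Maslov class zero, which gives the corollary.
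\end{proof}

\end{document}
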